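# Discrete duality and finite clusters in barely supercritical high-dimensional percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the size of non-giant clusters just above the percolation threshold in high dimensions. On every Hamming graph with $V$ vertices, including the hypercube, the second largest cluster at $p_c(1+\varepsilon)$ and the largest cluster at $p_c(1-\varepsilon)$ both have size $(2+o(1))\varepsilon^{-2}\log(\varepsilon^3V)$ whenever $V^{-1/3}\ll\varepsilon\ll1$. On high-dimensional $\mathbb Z^d$ we prove that the supercritical exponents are $\gamma'=1$ and $\Delta'=2$. On tori of fixed high dimension we prove that a unique giant emerges immediately above the critical window, and we find its size. The main tool is an exponential moment inequality, valid on every transitive graph, that controls supercritical clusters using only critical quantities.

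## 1. Introduction

Consider Bernoulli bond percolation on a vertex-transitive graph of degree $m$ with $V\le\infty$ vertices. Write $K$ for the cluster of a fixed vertex $o$ and $\mathcal C_j$ for the $j$th largest cluster. Put $\tau_p(x,y)=\mathbb P_p(x\leftrightarrow y)$ and $\chi(p)=\mathbb E_p|K|$. For sequences of finite graphs we always assume
$$\varepsilon\to0,\qquad \omega:=\varepsilon^3V\to\infty, \tag{1.1}$$
and "whp" means with probability tending to one.

In the Erdős–Rényi graph, the second largest cluster at $p_c(1+\varepsilon)$ and the largest at $p_c(1-\varepsilon)$ both have size $(2+o(1))\varepsilon^{-2}\log\omega$ [Bo, Ł]. This is the *discrete duality principle*. It is expected to hold on high-dimensional graphs in general, but the lace expansion, the main tool there, applies only up to the critical point.

### Hamming graphs

The Hamming graph $H(d,r)$ has vertex set $\mathbb Z_r^d$, and two vertices are adjacent if they differ in exactly one coordinate. The hypercube is $H(d,2)$. Following [BCHSS], define $p_c$ by $\chi(p_c)=\lambda V^{1/3}$, where $\lambda>0$ is a small fixed constant. The best previous results are as follows.

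- For $H(2,r)$ and $\varepsilon\gg V^{-1/3}(\log V)^{1/3}$, van der Hofstad, Luczak and Spencer [HLS] proved $|\mathcal C_2|\le2^8\varepsilon^{-2}\log\omega$ whp. They conjectured that $\varepsilon^{-2}\log\omega$ is the true order throughout (1.1).
- Bollobás, Kohayakawa and Łuczak [BKŁ] treated the hypercube when $\varepsilon$ is at least a suitable negative power of $d$. The critical window is exponentially narrower.
- For the hypercube throughout (1.1), van der Hofstad and Nachmias [HN] proved $|\mathcal C_1|=(2+o(1))\varepsilon V$ and $|\mathcal C_2|=o(\varepsilon V)$. They posed duality as an open problem.
- For the subcritical hypercube, [BCHSS] gave the upper bound $(2+o(1))\varepsilon^{-2}\log\omega$ on $|\mathcal C_1|$. Hulshof and Nachmias [HuN] gave a lower bound of the same order.

Both the supercritical second cluster and subcritical concentration are recorded as unresolved in [BBN].

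**Theorem 1.** *Take any sequence of Hamming graphs with $V=r^d\to\infty$, and assume (1.1). Then*
$$\frac{|\mathcal C_j|}{2\varepsilon^{-2}\log(\varepsilon^3V)}\longrightarrow1\quad\text{in probability}$$
*for every fixed $j\ge2$ at $p=p_c(1+\varepsilon)$, and for every fixed $j\geq1$ at $p=p_c(1-\varepsilon)$.*

On $H(2,r)$ we have $mp_c=1+O(V^{-1/3})$. So Theorem 1 contains the conjecture of [HLS], with the exact constant.

### The lattice

Fix $d>6$ and $\ell\ge1$, and join $x,y\in\mathbb Z^d$ when $0<\|x-y\|_1\le \ell$. Write $\langle x\rangle=\|x\|_\infty\vee1$. We assume
$$\tau_{p_c}(0,x)\asymp\langle x\rangle^{2-d}.\tag{T}$$
This is known for the nearest-neighbour model when $d\ge11$, and for every $d>6$ when $\ell$ is large [HHS, Ha, FH].

The subcritical susceptibility exponent $\gamma=1$ and the exponent $\beta=1$ for the density of the infinite cluster are classical in this setting [AN, BA]. The exponents for *finite* supercritical clusters have remained open; see [HH2]. Hutchcroft [H1] determined them under an $L^2$ boundedness condition, which forces the graph to be nonamenable. Gu, Hutchcroft and Li [GHL] recently found the exponents for the diffusivity and the time constant of the infinite cluster in $\mathbb Z^d$, and they point out that the finite cluster problem remains open.

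**Theorem 2.** *Assume (T). There are $c,C>0$ such that for $p=p_c(1+\varepsilon)$, $0<\varepsilon\le1/4$ and all $n\ge1$,*
$$c\,n^{-1/2}e^{-C\varepsilon^2n}\le\mathbb P_p(n\le|K|<\infty)\le C\,n^{-1/2}\exp\big(-c\min\{\varepsilon^2n,\,n^{c}\}\big).$$
*Consequently $\mathbb E_p[|K|^j;\,|K|<\infty]\asymp\varepsilon^{1-2j}$ for each integer $j\ge1$. That is, $\gamma'=1$ and $\Delta'=2$.*

Some cutoff in the exponent is necessary, because for fixed $p$ the tail is $\exp(-\Theta(n^{(d-1)/d}))$ [KZ]. We do not locate the crossover.

### The torus

Consider the quotient of this lattice modulo $L$, so that $V=L^d$. Put $p_c=p_c(\mathbb Z^d)$, and let $\theta(p)$ be the density of the infinite cluster in $\mathbb Z^d$. The critical window is well understood [BCHSS, HH1, HMS, BN]. Above it, [BCHSS] gives the upper bound $|\mathcal C_1|=O(\varepsilon V)$ in probability. A matching lower bound throughout (1.1) is singled out in [HN] as requiring new ideas.

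**Theorem 3.** *Assume (T) and (1.1), and let $p=p_c(1+\varepsilon)$. On the torus,*
$$\frac{|\mathcal C_1|}{\theta(p)V}\to1\quad\text{and}\quad\frac{|\mathcal C_2|}{\varepsilon V}\to0\quad\text{in probability}.$$
*There are also $c,C>0$ such that if $\varepsilon\le(\log V)^{-C}$, then whp*
$$c\,\varepsilon^{-2}\log(\varepsilon^3V)\le|\mathcal C_2|\le C\,\varepsilon^{-2}\log(\varepsilon^3V).$$

### The general inequality

Regard $\tau_p$ as a matrix. For a finite vertex set $S$ define
$$\operatorname{Cap}(S)=\sup\Big\{\sum_x\rho(x):\ \rho\ge0,\ \operatorname{supp}\rho\subseteq S,\ \tau_{p_c}\rho\le1\text{ everywhere}\Big\}.$$
This is increasing in $S$.

**Theorem 4.** *On every infinite, connected, locally finite transitive graph, if $0<\varepsilon<1$ and $p=p_c(1+\varepsilon)<1$, then for all $n\ge1$*
$$\mathbb E_p\big[e^{\varepsilon^2\operatorname{Cap}(K)/6};\ n\le|K|<\infty\big]\le\mathbb P_p(|K|\ge n).$$

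We start from the observation, used in [H2, DERST], that a finite cluster is unlikely to touch a large cluster of a lower parameter many times. We turn it into an exponential moment bound, so that by Jensen's inequality only the *expected* number of touches matters. That expectation can be bounded below using critical percolation alone.

Section 2 collects tools, and Section 3 proves the general inequalities. Section 4 gives lower bounds on cluster sizes. Sections 5, 6 and 7 prove Theorems 1, 2 and 3.

## 2. Notation and tools

Give the edges independent uniform labels in $[0,1]$, and call an edge $p$-open if its label is at most $p$. We write $K^p_B$ for the set of vertices joined by $p$-open paths to a vertex or set $B$. A superscript $H$, as in $K_B^{p,H}$ or $\tau^H_p$, restricts paths to the subgraph $H$. We put $K_x^{p,H}=\varnothing$ if $x\notin H$.

The graph $G-S$ is obtained by deleting the vertices of $S$. Let $w_S(x)$ be the number of neighbours of $x$ in $S$, and let $e(S,I)$ be the number of edges between disjoint sets $S$ and $I$. "BK" refers to the van den Berg–Kesten inequality. Constants $c,C$ may change from line to line.

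### 2.1 Known results

In our three families, $p_c\le1/2$ and $mp_c\asymp1$ when $V$ is large. We use the following facts.

**(I1)** $\mathbb P_{p_c}(|K|\ge n)\le Cn^{-1/2}$ for all $n$, and $\mathbb P_{p_c}(|K|\ge n)\ge cn^{-1/2}$ for $n\le cV^{2/3}$.

**(I2)** $\chi(p_c(1-s))\le C/s$ for $V^{-1/3}\ll s\ll1$. On Hamming graphs, $\chi(p_c(1-s))=(1+o(1))/s$ in this range, and $mp_c=1+O(m^{-1}+V^{-1/3})$.

For $\mathbb Z^d$ see [AN, BA, HH2], and for Hamming graphs see [BCHSS, Theorems 1.4–1.6]. We derive the torus versions below.

**(I3)** On $H(d,r)$, for $q\le p_c$ and $\xi\neq0$, the Fourier transform satisfies $0\le\hat\tau_q(\xi)\le Cd/|\xi|$, where $|\xi|$ is the number of nonzero coordinates of $\xi$. This is the infrared bound $\hat\tau_q\le C/(1-\hat D)$ of [BCHSS, Sections 5–6], where $D$ is the random walk step distribution.

**(I4)** Under (T), on $\mathbb Z^d$ we have $\tau_{p_c(1-s)}(0,x)\le C\langle x\rangle^{2-d}e^{-c\sqrt s\langle x\rangle}$. On the torus, $\tau_{p_c}(0,x)\asymp\langle x\rangle^{2-d}+V^{-2/3}$, and hence $\chi(p_c)\asymp V^{1/3}$ [HMS].

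**(I5)** On any transitive graph, $\mathbb P_p(|K|\ge n)\le(e/n)^{1/2}\exp(-n/(2\chi(p)^2))$ for $n\ge\chi(p)^2$ [AN].

**(I6)** On an infinite transitive graph, $\chi(p)$ is finite for $p<p_c$ and diverges as $p\uparrow p_c$. Also $\theta(p_c(1+\varepsilon))\ge c\varepsilon$ [AN, AB].

### 2.2 Explorations

An *$N$-exploration* starts from one vertex, which may be chosen at random independently of the labels. At each step it tests a previously untested edge from a found vertex to an unfound vertex, chosen using the earlier outcomes. If the edge is open, its outer endpoint is found. The exploration stops at the latest when $N$ vertices have been found. Put $\psi_N(a)=\mathbb E_a[|K|\wedge N]$.

The next lemma is a likelihood ratio computation of a familiar kind; compare [DM].

**Lemma 2.1.** *Let $a\le2/3$, $|s|\le1/4$ and $b=a(1+s)$. Suppose the event $\mathcal E$ and the variable $F$ are determined by an $N$-exploration. Then:*

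*(a)* $\displaystyle \mathbb P_b(\mathcal E)\ge\mathbb P_a(\mathcal E)\exp\Big(-\frac{(1+C|s|)s^2N}{2(1-a)}-C|s|\sqrt{\psi_N(a)/\mathbb P_a(\mathcal E)}\Big)$;

*(b)* $\mathbb P_b(\mathcal E)^2\le\mathbb P_a(\mathcal E)\exp(3ams^2N)$;

*(c)* $\big|a\frac{d}{da}\mathbb E_aF\big|\le3\sqrt{\psi_N(a)\,\mathbb E_aF^2}$.

*Proof.* Let $Y\le mN$ be the number of tests, and let $X\le|K|\wedge N$ be the number of open tested edges. Put $W=X-aY$. By optional stopping, $\mathbb E_aW^2=(1-a)\mathbb E_aX\le\psi_N(a)$.

Since $Y-X=((1-a)X-W)/a$, the log-likelihood ratio of $\mathbb P_b$ to $\mathbb P_a$ is
$$X\log(1+s)+(Y-X)\log\Big(1-\frac{as}{1-a}\Big)=-X\Big(\frac{s^2}{2(1-a)}+O(|s|^3)\Big)+O(|sW|).$$
Jensen's inequality under $\mathbb P_a(\cdot\mid\mathcal E)$ gives (a), because $\mathbb E_a[|W|\mid\mathcal E]^2\le\mathbb E_aW^2/\mathbb P_a(\mathcal E)$.

The likelihood ratio has second moment at most $(1+as^2/(1-a))^{mN}$, so Cauchy–Schwarz gives (b). Finally, $\frac d{da}\mathbb E_aF=\mathbb E_a[WF]/(a(1-a))$, which gives (c). ∎

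Part (c) with $F=|K|\wedge N$ gives $a\psi_N'(a)\le3\sqrt N\psi_N(a)$. With (I1), this shows that $\psi_N(p_c(1+\varepsilon))\le C\sqrt N$ for $N\le\varepsilon^{-2}$. By Markov's inequality and monotonicity, for $p\le p_c(1+\varepsilon)$ and all $n$,
$$\mathbb P_p(|K|\ge n)\le C(\varepsilon+n^{-1/2}),\qquad\psi_n(p)\le C(\varepsilon n+\sqrt n).\tag{2.1}$$

**Lifting the torus** (compare [HH1]). Explore from $0$ in $\mathbb Z^d$, testing only edges whose outer endpoint is not congruent modulo $L$ to a found vertex. The projection of this process explores a torus cluster. So the resulting set $\tilde K\subseteq K$ has the size distribution of a torus cluster. This gives the upper bounds in (I1) and (I2) on the torus.

### 2.3 A magnetization inequality

The following is a relative of the Aizenman–Barsky inequality [AB]. Its factor $\frac12$ produces the sharp constant in Theorem 1.

**Lemma 2.2.** *On a finite transitive graph, mark the vertices independently with probability $h$. Let $M$ be the probability that $K_o^q$ contains a mark. Then*
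$$h\le\frac M{\chi(q)}+\frac12(h+qmM)^2.$$

*Proof.* Suppose $K_o^q$ contains a mark. Choose an open tree rooted at $o$ that contains all marks of the cluster and in which every childless vertex is marked. For $v$ in the tree, let $c(v)\geq1$ be its number of children, plus one if $v$ is marked. The number of marks is
$$1+\sum_v(c(v)-1)\le1+\sum_v\binom{c(v)}2.$$

Associate $m+1$ events with $v$. One is that $v$ is marked. The others, one for each neighbour $x$, are that $vx$ is open and, disjointly, $x$ is connected to a mark. Their probabilities sum to at most $h+qmM$. If $v$ is in the tree, then $c(v)$ of these events occur disjointly from each other and from $\{o\leftrightarrow v\}$. Taking expectations and using BK gives $h\chi(q)\le M+\frac12\chi(q)(h+qmM)^2$. ∎

For every $n$ we also have
$$M\le h\psi_n(q)+\mathbb P_q(|K|\ge n).\tag{2.2}$$
On the torus take $q=p_c$ and $h=\delta/n$, where $n\le\delta V^{2/3}$. Lemma 2.2 and (I4) give $M\ge c\sqrt h$. Then (2.2) gives $\mathbb P_{p_c}(|K|\ge n)\ge(c\sqrt\delta-C\delta)n^{-1/2}$. Taking $\delta$ small proves the remaining part of (I1).

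Let $Z_n$ be the number of vertices in clusters of size at least $n$. By BK, $\operatorname{Var}Z_n\le V\chi$. Chebyshev's inequality and (I1) therefore give, on both finite families,
$$\mathbb P_{p_c}(|\mathcal C_1|<n)\le CnV^{-2/3}.\tag{2.3}$$

## 3. Sprinkling and capacity

In this section $G$ is any connected, locally finite transitive graph. The set $B$ is a vertex set with finite complement, which is no restriction when $G$ is finite. For $S$ disjoint from $B$ and parameters $p_1\le q<p<1$, put
$$J_S=K_B^{p_1,G-S},\qquad\Psi_S=e\big(S,K_B^{q,G-S}\big).$$

**Lemma 3.1.** *For $n\ge1$ and $N\ge0$,*
$$\sum_{S:\,|S|\ge n,\ S\cap B=\varnothing}\mathbb P_p(K=S)\,\mathbb E\big[e^{(p-q)\Psi_S};|J_S|\ge N\big]\le\mathbb P_p(|K|\ge n)\,\mathbb P(|K_B^{p_1}|\ge N).$$

*Proof.* Let $I=K_B^q$ and $Q=K_o^{p,G-I}$. Condition on $I$ and on the labels of all edges except those with exactly one endpoint in $I$. This determines $Q$ and $K_B^{p_1}$. The remaining labels are independent and uniform on $(q,1]$.

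Suppose $o\notin I$. Then $K_o^p$ avoids $B$ exactly when all edges between $Q$ and $I$ are $p$-closed, and in that case $K_o^p=Q$. This has conditional probability
$$\Big(\frac{1-p}{1-q}\Big)^{e(Q,I)}\le e^{-(p-q)e(Q,I)}.$$
Hence
$$\mathbb E\big[e^{(p-q)e(K_o^p,I)};\,K_o^p\cap B=\varnothing,\ |K_o^p|\ge n,\ |K_B^{p_1}|\ge N\big]\le\mathbb P(|Q|\ge n,\ |K_B^{p_1}|\ge N).$$

Given $I$ and $K_B^{p_1}$, the labels in $G-I$ are independent and uniform. So the right side is at most the right side of the lemma.

On the event $\{K_o^p=S\}$ with $S\cap B=\varnothing$, the $q$-cluster and the $p_1$-cluster of $B$ equal those in $G-S$. The latter are independent of that event. So the left side equals the left side of the lemma. ∎

Now fix $p_0>0$ with $\chi(p_0)<\infty$, and write $T=\tau_{p_0}$. For a finite set $S$ and a set $J$, define
$$\kappa(S,J)=\sup_{\rho,\sigma}\Big\{\langle\rho,T\sigma\rangle-\sum_{v:\ \max(T\rho(v),T\sigma(v))>1}T\rho(v)\,T\sigma(v)\Big\}.$$
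The supremum is over bounded $\rho,\sigma\ge0$ supported in $S$ and $J$ respectively. The quantity $\kappa$ is nonnegative and increasing in both sets. It is a lower bound for a kind of conductance between them.

**Lemma 3.2.** *Let $S$ and $I$ be disjoint, with $S$ and $U=G-S-I$ finite. Then*
$$p_0\,e(S,I)+p_0^2\sum_{x,y\in U}w_S(x)\,\tau^U_{p_0}(x,y)\,w_I(y)\ \ge\ \kappa(S,I).$$

*Proof.* For $a\in S$ and $b\in I$, let $\phi(a,b)$ be the probability that $a$ and $b$ are joined by a $p_0$-open path with all interior vertices in $U$. A union bound over the first and last edges shows that the left side is at least $\sum_{a,b}\phi(a,b)$.

Fix $\rho,\sigma$, and let $Z=\{v:\max(T\rho(v),T\sigma(v))>1\}$. Consider an open simple path from $s\in S$ to $z\in I$. Let $b$ be its first vertex in $I$, and let $a$ be its last vertex in $S$ before $b$. Either the path visits $Z$, or $a,b\notin Z$. By BK,
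$$T(s,z)\le\sum_{v\in Z}T(s,v)T(v,z)+\sum_{a\in S\setminus Z}\ \sum_{b\in I\setminus Z}T(s,a)\phi(a,b)T(b,z).$$
Multiply by $\rho(s)\sigma(z)$ and sum over $s$ and $z$. Since $T\rho(a)\le1$ and $T\sigma(b)\le1$, the last term contributes at most $\sum_{a,b}\phi(a,b)$. ∎

**Proposition 3.3.** *Let $p_0\le p_1<p<1$, and suppose $\delta:=(p-p_1)/p_0\le1$. Then*
$$\mathbb E\Big[e^{\delta^2\kappa(K_o^p,K_B^{p_1})/6};\,K_o^p\cap B=\varnothing,\ |K_o^p|\ge n,\ |K_B^{p_1}|\ge N\Big]\le\mathbb P_p(|K|\ge n)\,\mathbb P(|K_B^{p_1}|\ge N).$$

*Proof.* Fix $S$ and condition on $J_S=J$. For $t\ge p_1$ put
$$I_t=K_B^{t,G-S},\qquad U_t=G-S-I_t,\qquad f(t)=p_0\,\mathbb E[e(S,I_t)\mid J_S=J].$$
We differentiate $f$ in the manner of Duminil-Copin and Tassion [DT].

The set $I_t$ is determined by the finitely many edges of $G-S$ that are not inside $J$. These edges are conditionally independent, and each is $t$-closed with probability $1-t$ or $(1-t)/(1-p_1)$. Opening an edge from $I_t$ to $y\in U_t$ adds to $I_t$ the cluster of $y$ in $U_t$. Given $I_t$, the configuration in $U_t$ is ordinary $t$-percolation. Russo's formula gives
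$$f'(t)=\frac{p_0}{1-t}\,\mathbb E\Big[\sum_{x,y\in U_t}w_S(x)\tau_t^{U_t}(x,y)w_{I_t}(y)\ \Big|\ J_S=J\Big]\ \ge\ \frac{\kappa(S,J)-f(t)}{p_0}.$$
The inequality uses $t\ge p_0$, $I_t\supseteq J$ and Lemma 3.2.

Take $q=(p_1+p)/2$. Since $f(p_1)\geq 0$, integration gives $f(q)\ge(1-e^{-\delta/2})\kappa(S,J)$. Therefore
$$(p-q)\,\mathbb E[\Psi_S\mid J_S=J]=\frac\delta2f(q)\ge\frac{\delta^2}6\kappa(S,J).$$
Now apply Jensen's inequality, conditionally on $J_S$, in Lemma 3.1. As in that proof, $J_S$ is independent of $\{K_o^p=S\}$ and equals $K_B^{p_1}$ on this event. The claim follows. ∎

**Proof of Theorem 4.** Let $\Lambda$ be a finite set and $B=\Lambda^c$. Take $N=0$ and $p_0=p_1$ slightly below $p_c$. The function $\sigma=\mathbf 1_B/\chi(p_0)$ satisfies
$$1-|\Lambda|/\chi(p_0)\le T\sigma\le1.$$
Since $T\le\tau_{p_c}$ entrywise, we get $\kappa(S,B)\ge(1-|\Lambda|/\chi(p_0))\operatorname{Cap}(S)$. Apply Proposition 3.3, let $p_0\uparrow p_c$ using (I6), and then let $\Lambda$ increase to $G$. ∎

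On finite graphs we use Proposition 3.3 with $p_0=p_c$ and $B=\{z\}$. Let $\Pi$ be the number of pairs $(x,z)$ such that
$$|K_x^p|\ge n,\qquad|K_z^{p_1}|\ge N,\qquad z\notin K_x^p,\qquad\kappa(K_x^p,K_z^{p_1})\ge t.$$
If $p=p_c(1+\varepsilon)$ and $p_c\le p_1\le p_c(1+\varepsilon/2)$, then
$$\mathbb E\,\Pi\le V^2\,\mathbb P_p(|K|\ge n)\,\mathbb P_{p_1}(|K|\ge N)\,e^{-\varepsilon^2t/24}.\tag{3.1}$$

## 4. Lower bounds on cluster sizes

In this section $G$ is a Hamming graph or a torus, and $p=p_c(1\pm\varepsilon)$. From now on we write $k=\log\omega$. Note that $\varepsilon^{-2}k=o(V^{2/3})$.

**Proposition 4.1.** *Let $n<n'$ both be of order $\varepsilon^{-2}k$. Fix $\eta,A>0$, and put $a=p_c(1-An^{-1/2})$. Suppose that*
$$\mathbb P_a\big((1+\eta)n\le|K|<n'\big)\ge cn^{-1/2}\qquad\text{and}\qquad\limsup\frac{\varepsilon^2n'}{2(1-p_c)k}<1.\tag{4.1}$$
*Then, for every fixed $j$, whp $|\mathcal C_j|\ge n$ at parameter $p$.*

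*Proof.* **Step 1: one trial.** Let $R$ be any set with $|R|\le\varepsilon V/k^2$, and let $x$ be a uniform vertex. Let $\mathcal E_R$ be the event that
$$n\le|K_x^{G-R}|<n'\qquad\text{and}\qquad e(K_x^{G-R},R)\le m/\varepsilon.$$
By BK and averaging over $x$,
$$\mathbb E_a\big[|K_x|-|K_x^{G-R}|\big]\le\frac{\chi(a)^2|R|}V,\qquad\mathbb E_a\,e(K_x^{G-R},R)\le\frac{m\chi(a)|R|}V.$$
By (I2), $\chi(a)\le C\sqrt n$. So the probability that the first variable exceeds $\eta n$, or the second exceeds $m/\varepsilon$, is at most $C\sqrt k\,|R|/V=o(n^{-1/2})$. Hence $\mathbb P_a(\mathcal E_R)\ge cn^{-1/2}$.

The event $\mathcal E_R$ is determined by an $n'$-exploration, and $|p/a-1|=(1+o(1))\varepsilon$. Lemma 2.1(a) and (4.1) give a constant $c_1>0$ such that, uniformly in $R$,
$$\mathbb P_p(\mathcal E_R)\ge cn^{-1/2}\exp\Big(-\frac{(1+o(1))\varepsilon^2n'}{2(1-p_c)}-C\sqrt k\Big)\ge\varepsilon\,\omega^{-1+c_1}.\tag{4.2}$$

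**Step 2: many trials.** Let $p_-=p_c(1-\varepsilon)$. We build a set $R$ in rounds, starting from $R=\varnothing$. Between rounds, the labels in $G-R$ are unrevealed. Each edge leaving $R$ is either known to be $p$-closed, or known only to be $p_-$-closed. An edge of the second kind is $p$-open with conditional probability at most $C\varepsilon/m$.

In each round choose a uniform vertex $x$. If $x\in R$, do nothing. Otherwise proceed as follows.

1. Reveal the $p_-$-cluster of $x$, and call it $Q$.
2. While $|Q|<n'$ and some edge from $Q$ to $G-R-Q$ has unknown $p$-state, test that edge. If it is $p$-open, add to $Q$ the $p_-$-cluster of its outer endpoint.
3. If the loop ends with $|Q|<n'$, then $Q=K_x^{p,G-R}$. If $\mathcal E_R$ holds, test the edges between $Q$ and $R$. Call the round a *success* if they are all $p$-closed.
4. Add $Q$ to $R$.

Successful rounds yield distinct $p$-clusters of $G$ of size at least $n$. While $|R|\le\varepsilon V/k^2$, (4.2) shows that a round succeeds with conditional probability at least
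$$\varepsilon\omega^{-1+c_1}(1-C\varepsilon/m)^{m/\varepsilon}\ge c\,\varepsilon\omega^{-1+c_1}.$$

The loop makes at most $m(|K_x^{p,G-R}|\wedge n')$ tests. By (2.1), it therefore adds at most $C\varepsilon^2n'\le Ck$ clusters in expectation. Each has conditional expected size at most $\chi(p_-)\le C/\varepsilon$. So a round adds at most $Ck/\varepsilon$ vertices to $R$ in expectation.

Run $\lceil\varepsilon^2V/k^4\rceil$ rounds. By Markov's inequality, whp $|R|\le\varepsilon V/k^2$ throughout. Apart from this exceptional event, the number of successes dominates a binomial variable with mean at least $c\,\omega^{c_1}/k^4\to\infty$. ∎

**The lower bounds in Theorem 1.** Fix $\zeta\in(0,1)$, and choose $\eta>0$ with $(2-\zeta)(1+2\eta)<2$. Put $n=\lceil(2-\zeta)\varepsilon^{-2}k\rceil$ and $n'=\lceil(1+2\eta)n\rceil$. Since $p_c\to0$, the second condition in (4.1) holds.

Lemma 2.1(a), applied from $p_c$ to $a$, and (I1) give
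$$\mathbb P_a(|K|\ge(1+\eta)n)\ge cn^{-1/2}\exp\big(-(1+\eta+o(1))A^2/2-CA\big).$$
On the other hand, (I2) and (I5) give
$$\mathbb P_a(|K|\ge n')\le Cn^{-1/2}\exp\big(-(1+2\eta-o(1))A^2/2\big).$$
Here $c$ and $C$ do not depend on $A$. For a large fixed $A$, subtraction gives the first condition in (4.1). So Proposition 4.1 applies.

**The lower bound on $|\mathcal C_2|$ in Theorem 3.** Take $A=\eta=1$. Lemma 2.1(a) gives $\mathbb P_a(|K|\ge2n)\ge cn^{-1/2}$. By (I1), the first condition in (4.1) holds with $n'=C'n$ for a large constant $C'$. The second holds for $n=\lceil c'\varepsilon^{-2}k\rceil$ with $c'$ small.

## 5. Hamming graphs: the upper bounds

Fix $\zeta>0$ and put $n=\lceil(2+\zeta)\varepsilon^{-2}k\rceil$. At $p_c(1-\varepsilon)$, (I2) and (I5) show that the expected number of clusters of size at least $n$ is at most $\omega^{-\zeta/2+o(1)}\to0$.

It remains to show that $|\mathcal C_2|<n$ whp at $p=p_c(1+\varepsilon)$. Note that $m\to\infty$ and $pm\to1$.

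**Lemma 5.1.** *There is $C_1$ such that, for $q\le p_c$ and $|S|\le V^{3/4}$,*
$$\big\|\tau_q\mathbf 1_S-\chi(q)|S|/V\big\|_2^2\le C_1|S|.$$

*Proof.* The left side equals $V^{-1}\sum_{\xi\ne0}\hat\tau_q(\xi)^2|\hat{\mathbf 1}_S(\xi)|^2$. By (I3) and Parseval's identity, the frequencies with $|\xi|>d/100$ contribute at most $C|S|$.

There are at most $2^{d/10}r^{d/100}\le V^{1/8}$ other frequencies. They contribute at most $Cd^2V^{1/8}|S|^2/V$. This is at most $C|S|$, since $d\le\log_2V$. ∎

Call a set $S$ *$\eta$-sparse* if $\|w_S\|_2^2\le\eta m^2|S|$.

**Lemma 5.2.** *Fix $\eta\in(0,1)$. There is $c>0$ such that, for $V$ and $u$ large,*
$$\mathbb P_p(|K|=u,\ K\text{ is not $\eta$-sparse})\le4e^{-cu}.$$

*Proof.* Put $t=\lceil\eta m/4\rceil$ and $\delta=\eta^2/40$. Explore all of $K$. Call a test *late* if at least $t$ earlier tests had the same outer endpoint. Let $Y$ and $Y'$ count all tests and late tests, and let $X$ and $X'$ count the open edges among them.

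Each of these two sequences of outcomes is an initial segment of an independent Bernoulli$(p)$ sequence. If $|K|=u$, both have length at most $mu$. By Bernstein's maximal inequality, outside an event of probability $4e^{-cu}$ we then have
$$|X-pY|\le\delta u,\qquad|X'-pY'|\le\delta u.$$

Let $e(K)$ be the number of edges of $G$ inside $K$. Since $X=u-1$ and $Y\le mu-e(K)$, the first inequality gives $e(K)\le3\delta mu$.

Each open late test accounts for at least $t$ edges inside $K$, and these sets of edges are disjoint. So $X'\le12\delta u/\eta$. The second inequality then gives $Y'\le14\delta mu/\eta$.

If $x\notin K$, all $w_K(x)$ edges from $K$ to $x$ were tested, and $(w_K(x)-t)_+$ of these tests were late. Also $w_K(x)^2\le t\,w_K(x)+m(w_K(x)-t)_+$. Summing separately over $x\in K$ and $x\notin K$ gives
$$\|w_K\|_2^2\le2m\,e(K)+tmu+mY'\le\Big(6\delta+\frac\eta2+\frac{14\delta}\eta\Big)m^2u\le\eta m^2u.\qquad∎$$

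**Proposition 5.3.** *Fix $A$ and let $N=\lceil AV^{2/3}\rceil$. Whp no $p$-cluster has size in $[n,N]$.*

*Proof.* Fix a small $\eta>0$. We have $n\gg\log V$, because $\log V=k+3\log(1/\varepsilon)$. By Lemma 5.2, whp every cluster of size at least $n$ is $\eta$-sparse.

Let $q=p_c(1-\varepsilon\omega^{-1/6})$. By (I2), $\varepsilon\chi(q)\to\infty$ and $\chi(q)N/V\to0$. Mark the vertices with probability $h=\varepsilon^2/2$, and let $B$ be the marked set. By (2.2) and (I1), $M\le C\varepsilon$, so $M/\chi(q)=o(h)$. Lemma 2.2 now gives $qmM\ge(1-o(1))\varepsilon$. Since $p-q\geq\varepsilon q$,
$$(p-q)mM\ge(1-o(1))\varepsilon^2.\tag{5.1}$$

Apply Lemma 3.1 with no condition on $|J_S|$, average over $B$, and use Jensen's inequality. This gives
$$\sum_{S:\,|S|\ge n}\mathbb P_p(K=S)\,(1-h)^{|S|}\exp\big((p-q)\mathbb E\Psi_S\big)\le\mathbb P_p(|K|\geq n)\le C\varepsilon,\tag{5.2}$$
where
$$\mathbb E\Psi_S=\sum_xw_S(x)\,\mathbb P_q(x\text{ is connected to a mark in }G-S).$$

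By BK, the last probability is at least $M(1-\tau_q\mathbf 1_S(x))$. This also holds for $x\in S$, where the bound is nonpositive. If $S$ is $\eta$-sparse and $|S|\le N$, then Lemma 5.1 and Cauchy–Schwarz give
$$\mathbb E\Psi_S\ge M\big(m|S|-\langle w_S,\tau_q\mathbf 1_S\rangle\big)\ge mM|S|\Big(1-\frac{\chi(q)N}V-\sqrt{C_1\eta}\Big).$$

Insert this bound and (5.1) into (5.2). We obtain
$$\mathbb P_p(n\le|K|\le N,\ K\text{ is $\eta$-sparse})\le C\varepsilon\exp\Big(-\big(\tfrac12-\sqrt{C_1\eta}-o(1)\big)\varepsilon^2n\Big).$$
The expected number of such clusters is at most $V/n$ times this probability. It is therefore at most
$$C\omega^{\,1-(2+\zeta)(1/2-\sqrt{C_1\eta}-o(1))},$$
which tends to zero when $\eta$ is small enough. ∎

**Completion of the proof of Theorem 1.** We show that, for large fixed $A$, whp only one $p$-cluster has size at least $N$.

Let $T=\tau_{p_c}$ and $u=\chi(p_c)N/V\sim\lambda A$. For any sets $S,J$ of size $N$, Lemma 5.1 gives
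$$T\mathbf 1_S=u+f,\qquad T\mathbf 1_J=u+g,\qquad\|f\|_2^2,\ \|g\|_2^2\le C_1N.$$
Take $\rho=\mathbf 1_S/(2u)$ and $\sigma=\mathbf 1_J/(2u)$. Then $\langle\rho,T\sigma\rangle\ge(u-\sqrt{C_1})N/(4u^2)$.

Wherever $T\rho>1$ we have $T\rho\le f/u$, and likewise for $\sigma$ and $g$. So wherever $\max(T\rho,T\sigma)>1$ we have $T\rho\cdot T\sigma\le(f^2+g^2)/u^2$. It follows that
$$\kappa(S,J)\ge\frac{(u-\sqrt{C_1}-8C_1)N}{4u^2}\ge cV^{2/3}$$
when $A$ is large. By monotonicity, the same holds for all sets of size at least $N$.

Apply (3.1) with $p_1=p_c(1+\varepsilon/2)$, with both size thresholds equal to $N$, and with $t=cV^{2/3}$. If $\Pi>0$ then $\Pi\ge N^2$. Hence
$$\mathbb P(\Pi>0)\le C\omega^{2/3}\exp(-c\omega^{2/3})\to0.$$
So whp every $p$-cluster of size at least $N$ contains every $p_1$-cluster of size at least $N$.

A $p_1$-cluster of that size exists whp. Indeed, (2.3) provides a $p_c$-cluster of size at least $4n$. Proposition 5.3, applied with $\varepsilon/2$, forces the $p_1$-cluster containing it to have size greater than $N$.

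Thus whp exactly one $p$-cluster has size at least $N$. By Proposition 5.3, $|\mathcal C_2|<n$ whp. Together with Section 4, this proves Theorem 1. ∎

## 6. The lattice

To use Theorem 4, we show that clusters have capacity proportional to their volume, except with stretched exponentially small probability. The local bad events below are modelled on those of Kozma and Nachmias [KN]. The tree splitting argument is as in [H3].

**Proposition 6.1.** *Assume (T), and work on $\mathbb Z^d$ or the torus. There are $\alpha\in(0,1)$ and $c_0,C>0$ such that, if $n\le V^{2/3}$, $0\le\varepsilon\le1/4$ and $\varepsilon^2n\le n^\alpha$, then*
$$\mathbb P_{p_c(1+\varepsilon)}\big(|K|\ge n,\ \operatorname{Cap}(K)<c_0n\big)\le Ce^{-n^\alpha}.$$

*Proof.* We may assume that $n$ is large. Let $\Lambda_r(x)$ be the ball of radius $r$ about $x$ in the graph metric of $G$. Steps 1–4 concern percolation at $p_c$.

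**Step 1: the volume of a cluster in a ball.** Since $|\Lambda_r|\le\min(V,Cr^d)$ and $d>6$, (T) and (I4) give
$$\sum_{y,z\in\Lambda_r(x)}\tau_{p_c}(y,z)\le C\big(r^{d+2}+|\Lambda_r|^2V^{-2/3}\big)\le Cr^{4d/3}.$$
Put $u=\lceil C'r^{2d/3}\rceil$ with $C'$ large. By Markov's inequality, the probability that some cluster has at least $u$ points in $\Lambda_r(x)$ is at most $1/e$.

A finite tree of maximum degree $m$ with at least $jmu$ distinguished vertices contains $j$ disjoint subtrees with at least $u$ of them each. To see this, root the tree and repeatedly remove a minimal descendant subtree with at least $u$ distinguished vertices. Each removed subtree has at most $mu$ of them.

Let $F(x,r)$ be the event that some cluster has more than $r^{2d/3+1/24}$ points in $\Lambda_r(x)$. The splitting and BK give
$$\mathbb P_{p_c}(F(x,r))\le C\exp(-cr^{1/24}).\tag{6.1}$$

**Step 2: a local version.** Let $r\ge r_0$, where $r_0$ is a large constant, and put $R=r^{3d}$. Call $x$ *$r$-bad* if the configuration restricted to $\Lambda_R(x)$ has either of these properties:

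- $F(x,r)$ occurs;
- there are more than $r^{1/24}$ disjoint open paths from $\Lambda_r(x)$ to distance $R$ from $x$.

By (I1), one such path exists with probability at most $Cr^d(R-r)^{-1/2}\le1/e$. By BK and (6.1), $x$ is $r$-bad with probability at most $C\exp(-cr^{1/24})$.

Suppose a cluster meets $\Lambda_r(x)$ in two or more clusters of the restricted configuration. Then each of those reaches distance $R$. Hence, if $x$ is not $r$-bad, every cluster has at most
$$r^{2d/3+1/12}\le r^{d-9/4}\tag{6.2}$$
points in $\Lambda_r(x)$. The inequality uses $d\ge7$.

**Step 3: connected sets have few bad points.** Put $b=1/(8d^2)$, and let $r_0\le r\le n^b$. Suppose that some connected set of $n$ vertices containing $o$ has more than $n/r$ points that are $r$-bad. Choosing greedily, we find
$$j=\lceil n/(Cr^{3d^2+1})\rceil\ge c\sqrt n$$
such points at mutual distances greater than $2R$.

List these points as $x_1,\dots,x_j$ in their order along a traversal of a spanning tree, and put $x_0=o$. Then $\sum_i\operatorname{dist}(x_{i-1},x_i)\le2n$. By the arithmetic–geometric mean inequality, the number of sequences with this property is at most
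$$\binom{2n+j}j\big(C(1+2n/j)^d\big)^j\le(Cr^C)^j.$$
The events that the $x_i$ are $r$-bad are independent. So the supposition has probability at most $(Cr^Ce^{-cr^{1/24}})^j\le e^{-j}$, provided $r_0$ is large.

**Step 4: capacity.** Use Step 3 for all dyadic $r\in[r_0,n^b]$. For dyadic $r\in(n^b,n]$, use (6.1) and a union bound over $x\in\Lambda_n(o)$. The total failure probability is at most $C\exp(-n^{b/25})$.

Suppose no failure occurs, and let $S\subseteq K$ be a connected set of $n$ vertices containing $o$. Remove from $S$ the points that are $r$-bad for some dyadic $r\in[r_0,n^b]$. The remaining set $S'$ has at least $n/2$ points.

By (6.2), $|S\cap\Lambda_r(x)|\le Cr^{d-9/4}$ for all $x\in S'$ and all $r\ge1$; the cases $r<r_0$ and $r>n$ are trivial. Doubling the radius gives $|S'\cap\Lambda_r(y)|\le Cr^{d-9/4}$ for every vertex $y$. Therefore
$$\tau_{p_c}\mathbf 1_{S'}(y)\le C\sum_{r\text{ dyadic}}r^{2-d}r^{d-9/4}+CnV^{-2/3}\le C.$$
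This proves that $\operatorname{Cap}(S)\ge c_0n$.

**Step 5: changing the parameter.** Let $\mathcal E$ be the event that an exploration of $K$ finds $n$ vertices and that these have capacity less than $c_0n$. Put $\alpha=b/50$. Step 4 gives $\mathbb P_{p_c}(\mathcal E)\le C\exp(-n^{2\alpha})$. By Lemma 2.1(b),
$$\mathbb P_{p_c(1+\varepsilon)}(\mathcal E)\le C\exp\big(-\tfrac12n^{2\alpha}+Cn^\alpha\big)\le Ce^{-n^\alpha}.$$
Since capacity is increasing, $\mathcal E$ contains the event in the proposition. ∎

**Proof of Theorem 2.** Let $n_*=\lfloor\varepsilon^{-2/(1-\alpha)}\rfloor$. We prove the upper bound in three ranges.

For $n\le n_*$, Theorem 4, (2.1) and Proposition 6.1 give
$$\mathbb P_p(n\le|K|<\infty)\le C(\varepsilon+n^{-1/2})e^{-c_0\varepsilon^2n/6}+Ce^{-n^\alpha}\le Cn^{-1/2}e^{-c\varepsilon^2n}.$$

For $n_*<n\le\varepsilon^{-8}$, the bound at $n_*$ gives $C\exp(-c\varepsilon^{-2\alpha})\le C\exp(-cn^{\alpha/4})$.

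For $n>\varepsilon^{-8}$, note that by (T) every set $S$ of size $n$ satisfies $\tau_{p_c}\mathbf 1_S\le Cn^{2/d}$. Hence $\operatorname{Cap}(S)\ge c\sqrt n$. Theorem 4 gives the bound $\exp(-c\varepsilon^2\sqrt n)\le\exp(-cn^{1/4})$.

In the last two ranges a factor $n^{-1/2}$ can be inserted by changing the constants. This proves the upper bound.

For the lower bound, (I1) gives $\mathbb P_{p_c}(n\le|K|<C'n)\ge cn^{-1/2}$ for a large integer $C'$. By Lemma 2.1(a), the same event has $\mathbb P_p$-probability at least $cn^{-1/2}\exp(-C\varepsilon^2n-C\varepsilon\sqrt n)$. This suffices, since $\varepsilon\sqrt n\le1+\varepsilon^2n$.

Multiplying both bounds by $n^{j-1}$ and summing over $n$ gives the moment estimates. ∎

## 7. The torus

We first count the vertices in large clusters.

**Lemma 7.1.** *Fix $A\ge1$, and let $n=\lceil A\varepsilon^{-2}\rceil$ and $p=p_c(1+\varepsilon)$. Whp on the torus,*
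$$|Z_n-\theta(p)V|\le CA^{-1/2}\varepsilon V,$$
*where $C$ does not depend on $A$.*

*Proof.* **The mean.** Use the coupling $\tilde K\subseteq K$ in $\mathbb Z^d$ from Section 2.2. By Theorem 2,
$$\mathbb P_p(|\tilde K|\ge n)\le\theta(p)+CA^{-1/2}\varepsilon.$$
For the matching lower bound, it suffices to show that $\mathcal E=\{|\tilde K|<n,\ |K|\ge2n\}$ has probability $o(\varepsilon)$.

First work at $p_-=p_c(1-\varepsilon)$, arguing as in [HH1]. If $y\in K\setminus\tilde K$, take an open path from $0$ to $y$, and let $v$ be the vertex just after its last visit to $\tilde K$. The open edge leading to $v$ was not tested, so $v$ is congruent to some $v'\in\tilde K$ with $v'\neq v$. For some $w$, the connections $0\leftrightarrow w$, $w\leftrightarrow v$, $w\leftrightarrow v'$ and $v\leftrightarrow y$ then occur disjointly. By BK and translation invariance,
$$\mathbb E_{p_-}|K\setminus\tilde K|\le\chi(p_-)^2\sum_{v\equiv v',\ v\ne v'}\tau_{p_-}(0,v)\,\tau_{p_-}(0,v').$$
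In each term, one of $v,v'$ has sup norm at least $L/2$. So (I2) and (I4) bound the right side by
$$C\varepsilon^{-3}\sum_{j\ge1}j^{d-1}(jL)^{2-d}e^{-c\sqrt\varepsilon jL}\le C\varepsilon^{-4}/V.$$
Markov's inequality gives $\mathbb P_{p_-}(\mathcal E)\le C\varepsilon/\omega=o(\varepsilon)$.

The event $\mathcal E$ is determined by a $2n$-exploration: first find $\tilde K$, then continue without restriction. Suppose $\mathbb P_p(\mathcal E)\ge\delta\varepsilon$ along a subsequence. Lemma 2.1(a), applied from $p$ to $p_-$, and (2.1) would give $\mathbb P_{p_-}(\mathcal E)\ge c(A,\delta)\varepsilon$, a contradiction. Hence $\mathbb P_p(\mathcal E)=o(\varepsilon)$.

**The variance.** We use the two-function inequality of [OSSS]. If $f,g$ are $\{0,1\}$-valued and an algorithm determining $f$ queries the edge $e$ with probability $\delta_e$, then
$$\operatorname{Cov}(f,g)\le\sum_e\delta_e\,\mathbb P(e\text{ is pivotal for }g).$$
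On the torus take $f=\mathbf 1\{|K_x|\ge n\}$ and $g=\mathbf 1\{|K_y|\ge n\}$, and use translates of a single $n$-exploration. For each edge, the query probabilities summed over $x$ are at most $2\psi_n(p)$. Russo's formula, Lemma 2.1(c) and (2.1) give
$$\operatorname{Var}Z_n\le2\psi_n(p)\,V\,\frac d{dp}\mathbb P_p(|K|\ge n)\le C(A)\,V/\varepsilon=o(\varepsilon^2V^2).$$
Chebyshev's inequality completes the proof. ∎

**Proof of Theorem 3.** Call a set $S$ *$n$-fat* if $|S|\ge n$ and $\operatorname{Cap}(S)\ge c_0n$. By (I4), $\tau_{p_c}\ge cV^{-2/3}$ everywhere on the torus. So if $S$ is $n$-fat and $J$ is $N$-fat, then
$$\kappa(S,J)\ge cV^{-2/3}\operatorname{Cap}(S)\operatorname{Cap}(J)\ge c\,nNV^{-2/3}.$$
We apply (3.1) twice, with $t=c\,nNV^{-2/3}$.

**The giant.** Fix a small $\eta>0$ and a large $A$. Take $p_1=p_c$, $N=\lceil\eta V^{2/3}\rceil$ and $n=\lceil A\varepsilon^{-2}\rceil$. By (2.3) and Proposition 6.1, an $N$-fat $p_c$-cluster exists with probability at least $1-C\eta-o(1)$. Let $K^*$ be the $p$-cluster containing one of them.

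At most $\Pi/N$ vertices lie in $n$-fat $p$-clusters other than $K^*$. By (3.1),
$$\mathbb E\,\Pi/N\le C\eta^{-3/2}e^{-c\eta A}\,\varepsilon V.$$
By Proposition 6.1, the expected number of vertices in $p$-clusters of size at least $n$ that are not $n$-fat is at most $CVe^{-n^\alpha}=o(\varepsilon V)$.

Given $\delta>0$, choose $\eta$ small and then $A$ large. With probability at least $1-\delta-o(1)$, all but $\delta\varepsilon V$ of the $Z_n$ vertices in clusters of size at least $n$ lie in $K^*$. Now use Lemma 7.1, together with $n=o(\varepsilon V)$ and $\theta(p)\ge c\varepsilon$. This gives $|\mathcal C_1|/(\theta(p)V)\to1$ and $|\mathcal C_2|/(\varepsilon V)\to0$ in probability.

**The second cluster.** Assume $\varepsilon\le(\log V)^{-1/\alpha}$. Take
$$\varepsilon_1=\min(\varepsilon/2,\ V^{-1/3}\log V),\quad p_1=p_c(1+\varepsilon_1),\quad N=\lfloor V^{2/3}\rfloor,\quad n=\lceil C_2\varepsilon^{-2}k\rceil.$$
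For large $V$ we have $n^\alpha\ge\log^2V\ge\varepsilon^2n$ and $N^\alpha\ge\log^2V\geq\varepsilon_1^2N$. By Proposition 6.1 and a union bound, whp every $p$-cluster of size at least $n$ is $n$-fat, and every $p_1$-cluster of size at least $N$ is $N$-fat.

By the first part, applied with $\varepsilon_1$, whp some $p_1$-cluster has size at least $c\varepsilon_1V\ge N$. If two $p$-clusters have size at least $n$, one of them avoids it, and then $\Pi\ge c\,n\varepsilon_1V$. But (3.1) and (2.1) give
$$\frac{\mathbb E\,\Pi}{n\varepsilon_1V}\le\frac{C\varepsilon V}n\,e^{-c\varepsilon^2n}\le C\omega^{1-cC_2},$$
which tends to zero when $C_2$ is large. Hence $|\mathcal C_2|<n$ whp. The lower bound was proved in Section 4. ∎
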